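\documentclass[11pt,a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=3cm,right=3cm,bottom=4cm]{geometry}
\title{Nef cones of symmetric products of a general curve below the gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\vv}{\mathbf{v}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}
\maketitle

\begin{abstract}
Let $C$ be a very general curve of genus $g$. For $d\geq3$ smaller than the gonality, the nef cone of the symmetric product $C_d$ has been known only when $d=g/2$. We determine it for even $g$ and all $d\geq g/2+1-\sqrt g/6$, showing that the divisors subordinate to a minimal pencil span an extremal ray of the cone of curves. For odd $g$ we find the integer part of the nef slope in the same range. We also determine the nef slope up to a factor of two for every $d$.
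\end{abstract}

\section{Introduction}
Correspondences between algebraic curves are among the oldest topics in algebraic geometry, and a basic question about them is how large their genus can be. Let $B$ and $C$ be smooth complex projective curves, with $C$ of genus $g$. Let $Z\subset B\times C$ be an integral curve of degree $d$ over $B$ and $n$ over $C$. The Castelnuovo--Severi inequality says that
\begin{equation}\label{eq:cs}
p_a(Z)\leq d\,g(B)+ng+(d-1)(n-1).
\end{equation}
Equality holds for the graph of a map $C\to\p^1$ of degree $d$. When $d$ is smaller than the gonality of $C$ there is no such map, and one may ask for the sharp form of (\ref{eq:cs}).

This is a question about the \textit{nef cone} of the symmetric product $C_d$. Write $x$ for the class of the divisor $q+C_{d-1}$ and $\theta$ for the pullback of the theta divisor. The correspondence defines a map $B\to C_d$ along which $x$ has degree $n$, and the degree of $\theta$ is the difference between the two sides of (\ref{eq:cs}). The best improvement of (\ref{eq:cs}) proportional to $n$ is therefore given by the \textit{nef slope}
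\[\nu_d(C):=\max\{t\in\mathbb{R}\mid \theta-tx\text{ is nef on }C_d\}.\]
Our aim is to compute this number for a very general curve, in a range of degrees that grows with the genus.

\bigskip

Let $C$ be very general. Then $x$ and $\theta$ span $N^1(C_d)_{\mathbb R}$, and one boundary ray of the nef cone is spanned by the class $dgx-\theta$, which vanishes on the small diagonal \cite[Lemma 2.2]{Pa}. Knowing the nef cone thus amounts to knowing $\nu_d(C)$, a problem that goes back to Kouvidakis \cite{Ko}.

The nef slope vanishes exactly when $d$ is at least the gonality $\lfloor (g+3)/2\rfloor$. For $d=2$, Kouvidakis showed that $\nu_2(C)=g-\sqrt g$ when $g$ is a square. Ciliberto and Kouvidakis \cite{CK} and Ross \cite{Ro} derived the same formula for $g\geq10$ from Nagata's conjecture, a proof of which has now appeared in \cite{OA}. For $d\geq3$ below the gonality, the only exact value of which we are aware is due to Pacienza \cite[Theorem 1.1]{Pa}, who proved that $\nu_{g/2}(C)=2$ for even $g$. See \cite[\S1.1]{BKLV} for an account of the problem.

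\bigskip

Throughout the paper we assume that $2\leq d\leq (g+1)/2$ and set
\[\tau:=g-2d+2\geq1.\]
This is the negative of the Brill--Noether number $\rho(g,1,d)$. Our first result holds in all degrees.

\begin{thm}\label{thm:bounds}
For a very general curve $C$ of genus $g$,
\[\frac{\tau}{2}\ \leq\ \nu_d(C)\ \leq\ \begin{cases}\tau&\text{if $g$ is even,}\\ \frac{g}{g+1}(\tau+1)&\text{if $g$ is odd.}\end{cases}\]
\end{thm}

The upper bound comes from a classical computation on the curve
\[\Gamma_d(l):=\{D\in C_d\mid D\leq D'\text{ for some }D'\in l\}\]
of divisors subordinate to a pencil $l$ of minimal degree. Our main result shows that in even genus this curve is extremal, as long as $d$ is within a multiple of $\sqrt g$ of the gonality.

\begin{thm}\label{thm:main}
Let $C$ be a very general curve of genus $g\geq 9\tau^2$. Then $\theta-\tau x$ is nef on $C_d$. Consequently:
\begin{enumerate}
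\item[(i)] If $g$ is even, then
\[\mathrm{Nef}(C_d)=\mathbb{R}_{\geq0}\,(dgx-\theta)+\mathbb{R}_{\geq0}\,\bigl(\theta-(g-2d+2)x\bigr).\]
The cone of curves is spanned by the small diagonal and by $\Gamma_d(l)$, where $l$ is a $g^1_{g/2+1}$.
\item[(ii)] If $g$ is odd, then $\lfloor\nu_d(C)\rfloor=g-2d+2$.
\end{enumerate}
\end{thm}

In this range, for either parity of $g$, the determinant of the secant bundle $L^{[d]}$ of a line bundle $L$ is therefore nef if and only if $\deg L\geq 3d-3$. Moreover, (\ref{eq:cs}) improves to
\[p_a(Z)\leq d\,g(B)+(d-1)(3n-1).\]
Some restriction on $d$ is necessary. We show in Remark \ref{rem:range} that $\theta-\tau x$ is not nef if $g\to\infty$ and $d/g$ tends to a limit in $(0,4/9)$. We do not determine the optimal range, nor the exact slope in odd genus.

\bigskip

The proof of Theorem \ref{thm:main} uses two specialisations, one after the other. We first place $C$ on a K3 surface of Picard rank one, following Lazarsfeld \cite{L1}. There we show that a curve in $C_d$ on which $\theta-\tau x$ is negative consists of divisors subordinate to pencils of degree less than $d+\tau$. The tools are Bridgeland's tilted categories \cite{Br} and the positivity lemma of Bayer and Macr\`i \cite{BM1}. We then degenerate $C$ to a cuspidal rational curve, as in the work of Eisenbud and Harris \cite{EH}, and count ramification in the manner of the Pl\"ucker formula. This count gives the sharp constant, but it fails for families of divisors with points of very high multiplicity. The pencils found in the first step prevent such families from occurring in the limit.

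Section \ref{sec:prelim} fixes notation and Section \ref{sec:pos} gives the form of the positivity lemma that we need. Theorem \ref{thm:bounds} follows in Section \ref{sec:bounds}. The pencils are constructed in Section \ref{sec:pencils}, and Section \ref{sec:cusp} completes the proof of Theorem \ref{thm:main}.

\section{Preliminaries on symmetric products}\label{sec:prelim}
The letter $B$ always denotes a smooth connected projective curve. Let $Y$ be either an integral projective Gorenstein curve of arithmetic genus $g$, with $H=\omega_Y$, or a K3 surface with a polarisation $H$ of degree $2g-2$. Let $\pi:B\times Y\to B$ be the projection. We omit pullbacks of line bundles from the notation.

A \textit{family of degree $e$ on $Y$} is a closed subscheme $Z\subset B\times Y$ that is finite and flat of degree $e$ over $B$. We set
\[x(Z):=\frac{H\cdot[Z]}{2g-2}\geq0,\qquad \delta(Z):=-\deg\pi_*\oo_Z,\qquad \theta(Z):=(g+e-1)x(Z)-\delta(Z).\]
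A finite base change multiplies these numbers by its degree. If $\R$ is a coherent sheaf on $B\times Y$ whose support is finite over $B$, with associated $1$-cycle $[\R]$, then Riemann--Roch gives
\begin{equation}\label{eq:rr}
\deg\pi_*\R(H)=\deg\pi_*\R+H\cdot[\R].
\end{equation}
When $Y$ is a curve, $x(Z)$ is the degree of $Z$ over $Y$. When $Y=C$ is a smooth curve we have $c_1(L^{[e]})=\theta+(\deg L-g-e+1)x$ by \cite[Chapter VIII, \S2]{ACGH}. Hence $x(Z)$ and $\theta(Z)$ are the degrees of $x$ and $\theta$ along $B\to C_e$. For every family of degree $d$,
\begin{equation}\label{eq:class}
\theta(Z)-\tau x(Z)=(3d-3)x(Z)-\delta(Z).
\end{equation}

\begin{lem}\label{lem:gamma}
Let $l$ be a $g^1_k$ on $C$ with $k>d$. Then
\[\theta\cdot\Gamma_d(l)=\frac{g(k-d)}{k-1}\,x\cdot\Gamma_d(l).\]
\end{lem}
\begin{proof}
By \cite[Chapter VIII, Lemma 3.2]{ACGH}, the class of $\Gamma_d(l)$ is
\[\sum_{j=0}^{d-1}\binom{k-g-1}{j}\frac{x^j\theta^{d-1-j}}{(d-1-j)!}.\]
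Since $x^{d-i}\theta^i=g!/(g-i)!$, Vandermonde's identity gives $x\cdot\Gamma_d(l)=\binom{k-1}{d-1}$ and $\theta\cdot\Gamma_d(l)=g\binom{k-2}{d-1}$.
\end{proof}

We also need the following standard fact (cf.~\cite[Proposition 1.4.14]{L2}).

\begin{lem}\label{lem:special}
Let $\mathcal{Y}\to T$ be a projective morphism to an irreducible variety. A line bundle $\mathcal N$ on $\mathcal Y$ that is nef on one fibre is nef on the very general fibre.
\end{lem}
\begin{proof}
Let $\mathcal M$ be relatively ample. For every $j\geq1$, the bundle $\mathcal N^j\otimes\mathcal M$ is ample on the given fibre, hence on all fibres over a dense open subset of $T$.
\end{proof}

In particular, a rational class $\theta-tx$ that is nef for one smooth curve of genus $g$ is nef for the very general one.

\section{A positivity lemma on K3 surfaces}\label{sec:pos}
In Sections \ref{sec:pos}--\ref{sec:pencils}, $S$ is a K3 surface with $\mathrm{Pic}(S)=\mathbb{Z}H$, where $H$ is ample and $H^2=2g-2$. We write the Mukai vector of a sheaf or complex $F$ as $v(F)=(r,c,s)$, where $r$ is the rank, $c_1(F)=cH$ and $s=\chi(F)-r$. The slope of a sheaf is $c/r$. A slope stable torsion-free sheaf satisfies Mukai's inequality $v(F)^2\geq-2$ (see \cite[\S6.1]{HL}), that is,
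\begin{equation}\label{eq:mukai}
rs\leq (g-1)c^2+1.
\end{equation}

Fix coprime positive integers $a$ and $n$. Let $\mathsf T$ consist of the sheaves whose quotients of positive rank all have slope $>-a/n$. Let $\mathsf F$ consist of the torsion-free sheaves whose non-zero subsheaves all have slope $\leq -a/n$. The complexes $Q$ with $H^0(Q)\in\mathsf T$, $H^{-1}(Q)\in\mathsf F$ and no other cohomology form the heart $\mathsf A$ of a bounded t-structure on $D^b(S)$ \cite[\S6]{Br}. This abelian category is noetherian \cite[Lemma 6.17]{MS}. Put
\[\ell(r,c,s):=nc+ar,\qquad w_0:=\frac{(g-1)a^2+1}{n^2}.\]
The function $\ell$ is non-negative on $\mathsf A$, and it is positive on sheaves of positive rank in $\mathsf T$.

Let $F\in\mathsf T$ be a non-zero torsion-free sheaf with $v(F)=(r_0,c_0,s_0)$. For a real number $w\geq w_0$ we consider the linear form
\[\lambda_w(r,c,s):=s-wr-\frac{s_0-wr_0}{\ell(F)}\,\ell(r,c,s),\]
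which vanishes on $v(F)$. We call $F$ \textit{$w$-semistable} if $\lambda_w(A)\leq0$ for all subobjects $A\subset F$ in $\mathsf A$. For $w>w_0$ this is Bridgeland semistability. The next lemma is the familiar observation that objects with minimal $\ell$ cannot be destabilised.

\begin{lem}\label{lem:minimal}
If $A\subset F$ is a subobject with $\lambda_w(A)>0$, then $A$ is a torsion-free sheaf in $\mathsf T$ and $0<\ell(A)<\ell(F)$. In particular, if $\ell(F)=1$, then $F$ is $w$-semistable for all $w\geq w_0$.
\end{lem}
\begin{proof}
Let $Q=F/A$. The cohomology sequence shows that $A$ is a sheaf and that $0\to H^{-1}(Q)\to A\to F$ is exact. So $A$ is torsion-free and $\ell(A)>0$.

Suppose that $\ell(Q)=0$. Then $H^0(Q)$ has finite length, and $H^{-1}(Q)$ is an iterated extension of slope stable sheaves of slope $-a/n$. Each of these has rank at least $n$, so it satisfies $s\leq w_0r$ by (\ref{eq:mukai}). Hence $\lambda_w(Q)\geq0$, which contradicts $\lambda_w(A)>0$.
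\end{proof}

Let $p:B\times S\to S$ be the projection. For a coherent sheaf $\F$ on $B\times S$ we define
\[\vv(\F):=v\bigl(Rp_*(\F\otimes L_0)\bigr),\]
where $L_0$ is a line bundle on $B$ with $\chi(L_0)=0$. This is additive in exact sequences. If $F$ is a sheaf on $S$, $N$ is a line bundle on $B$, and $\R$ has support finite over $B$, then
\begin{equation}\label{eq:vv}
\vv(p^*F\otimes N)=(\deg N)\,v(F),\qquad \vv(\R)=\Bigl(0,\frac{H\cdot[\R]}{2g-2},\deg\pi_*\R\Bigr).
\end{equation}
In particular $\vv(I_Z)=(0,-x(Z),\delta(Z))$ for a family $Z$ on $S$.

The following is the positivity lemma of \cite{BM1}, with some fibres allowed to be unstable. We include a proof, which follows the ideas of \cite{AP} and \cite{BM1}.

\begin{lem}\label{lem:pos}
Let $\F$ be a coherent sheaf on $B\times S$, flat over $B$, whose fibres $\F_b$ are non-zero torsion-free sheaves in $\mathsf T$. Let $\lambda_w$ be the form attached to their Mukai vector. If infinitely many fibres are $w$-semistable, then $\lambda_w(\vv(\F))\leq0$.
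\end{lem}
\begin{proof}
For a line bundle $L$ on $B$, put $\Phi(L)=Rp_*(\F\otimes L)$. The triangles $\Phi(L(-b))\to\Phi(L)\to\F_b$ show that $\lambda_w(\Phi(L))$ does not depend on $L$.

Choose a very ample line bundle $M$ on $B$ with linearly independent sections $\sigma_0,\sigma_1$. For $j\gg0$ the complex $\Phi(M^j)$ is a sheaf, so its cohomology with respect to $\mathsf A$ lies in degrees $0$ and $1$. Let $G_j\in\mathsf A$ be the cohomology in degree $1$. For any non-zero section $\sigma$ of $M$, the cone of $\sigma:\Phi(M^j)\to\Phi(M^{j+1})$ is an iterated extension of fibres of $\F$, so it lies in $\mathsf A$. Hence $\sigma:G_j\to G_{j+1}$ is an epimorphism. As $\mathsf A$ is noetherian, $\sigma_0:G_j\to G_{j+1}$ is an isomorphism for $j\gg0$. Fix such a $j$. Then $\sigma_0^{-1}\sigma_1-\zeta$ is an epimorphism of $G_j$ for every $\zeta\in\mathbb C$. Since $\mathrm{End}(G_j)$ is finite-dimensional, some product of these epimorphisms is zero. Thus $G_j=0$ and $\Phi(M^j)\in\mathsf A$.

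Now let $\mathfrak b$ be a reduced divisor of large degree on $B$, consisting of points with $w$-semistable fibre. The sheaf $\F$ is torsion-free, so $p_*(\F\otimes M^j(-\mathfrak b))=0$. Therefore $\Phi(M^j(-\mathfrak b))$ is a sheaf placed in degree $1$, and its cohomology with respect to $\mathsf A$ lies in degrees $1$ and $2$. It follows that
\[\Phi(M^j)\to\bigoplus_{b\in\mathfrak b}\F_b\]
is a monomorphism in $\mathsf A$. So $\Phi(M^j)$ is an iterated extension of subobjects of $w$-semistable fibres, and $\lambda_w(\Phi(M^j))\leq0$.
\end{proof}

\section{Bounds for the nef slope -- proof of Theorem \ref{thm:bounds}}\label{sec:bounds}
The nef cones of the Hilbert schemes of points of $S$ are described in \cite{BM2}. We only need some explicit nef classes, and these follow directly from Section \ref{sec:pos}.

\begin{prop}\label{prop:hilb}
For every family $Z$ of degree $e\geq1$ on $S$ and every integer $n\geq1$,
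\[\delta(Z)\leq\Bigl(\frac gn+n(e-1)\Bigr)x(Z).\]
\end{prop}
\begin{proof}
Take $a=1$ and $w=w_0=g/n^2$. The fibres of $I_Z$ have Mukai vector $(1,0,1-e)$ and $\ell=1$. By Lemmas \ref{lem:minimal} and \ref{lem:pos},
\[0\geq\lambda_w(\vv(I_Z))=\delta(Z)-n(e-1+w)x(Z).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounds}]
The upper bound is Lemma \ref{lem:gamma} for a pencil of degree $k=\lfloor(g+3)/2\rfloor$. For the lower bound we may take $C$ to be a smooth member of $|H|$, by Lemma \ref{lem:special}. A family $Z$ of degree $d$ on $C$ is also a family on $S$, with the same invariants. Proposition \ref{prop:hilb} with $n=2$ gives $\theta(Z)\geq(g/2-d+1)x(Z)$, as required.
\end{proof}

\begin{rem}\label{rem:range}
We have
\[(\theta-tx)^d=d!\sum_{j=0}^d\binom{g}{d-j}\frac{(-t)^j}{j!}=d!\,L_d^{(g-d)}(t),\]
where $L_d^{(g-d)}$ is a Laguerre polynomial. As $\theta-tx$ is ample for $0\leq t<\nu_d(C)$, the nef slope is at most the smallest zero of this polynomial. Let $g\to\infty$ and $d/g\to\alpha\in(0,1/2)$. The zeros, divided by $g$, have a limiting distribution with support $[(1-\sqrt\alpha)^2,(1+\sqrt\alpha)^2]$ by \cite[Theorem 3.1]{DS}. Hence
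\[\limsup \nu_d(C)/g\leq(1-\sqrt\alpha)^2.\]
For $\alpha<4/9$ the right-hand side is less than $1-2\alpha=\lim\tau/g$, so $\theta-\tau x$ is not nef. For $\alpha=1/4$ it equals $(1-2\alpha)/2$, so the factor $1/2$ in Theorem \ref{thm:bounds} cannot be improved.
\end{rem}

We draw two further consequences for use in the next section. Taking $n=\lceil\sqrt g\rceil$ in Proposition \ref{prop:hilb} gives
\begin{equation}\label{eq:sqrt}
\delta(Z)\leq(e\sqrt g+e-1)\,x(Z).
\end{equation}
For a single quotient of $\pi_*\oo_Z$ there is a bound that does not involve the degree.

\begin{lem}\label{lem:quot}
Let $Z$ be a family on $S$ and $N$ a line bundle on $B$. If there is a non-zero map $\psi:\pi_*\oo_Z\to N^{-1}$, then $\deg N\leq(4\sqrt g+2)\,x(Z)$.
\end{lem}
\begin{proof}
Put $\kappa=2\sqrt g+1$. After a finite base change we have $[Z]=Z_1+\dots+Z_e$, where $Z_i$ is the graph of a map $q_i:B\to S$ and repetitions are allowed. Let $I_i$ be the ideal of $Z_i$ and $y_i=x(Z_i)$. We order the graphs so that $y_1\geq\dots\geq y_e$.

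Let $P_{ij}$ be the restriction of $I_j$ to $Z_i\cong B$, modulo torsion. It is a line bundle if $Z_i\neq Z_j$. Otherwise it is $q_i^*\Omega_S$, which has rank $2$ and degree $0$. If $P$ is a quotient line bundle of $P_{ij}$, then the kernel of $I_j\to P$ defines a family of degree $2$ with $\delta=-\deg P$ and $x=y_i+y_j$. By (\ref{eq:sqrt}), the minimal Harder--Narasimhan slope of $P_{ij}$ is thus at least $-\kappa(y_i+y_j)$.

The product $I_1\cdots I_e$ annihilates $\oo_Z$ over the generic point of $B$, hence everywhere by flatness. Let $i\geq1$ be the least index such that $\psi$ vanishes on $\pi_*(I_1\cdots I_i\oo_Z)$. Then $\psi$ induces a non-zero map $\bigotimes_{j<i}P_{ij}\to N^{-1}$. In characteristic zero the minimal slope is additive under tensor products. Therefore
\[\deg N\leq\kappa\sum_{j<i}(y_i+y_j)\leq2\kappa\sum_{j<i}y_j\leq2\kappa\,x(Z).\qedhere\]
\end{proof}

\section{Negative curves and pencils}\label{sec:pencils}
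In this section we locate the curves on which $\theta-\tau x$ could be negative.

\begin{prop}\label{prop:pencil}
Assume that $g\geq9\tau^2$. Let $C\in|H|$ be smooth, and let $D$ be a family of degree $d$ on $C$ with $\theta(D)<\tau x(D)$. Then every fibre of $D$ is contained in an effective divisor on $C$ of degree $d+\tau-1$ that moves in a pencil.
\end{prop}

\begin{proof}
We may replace $B$ by a finite cover. We apply Section \ref{sec:pos} with $a/n=2/3$, so that $\ell=3c+2r$ and $w_0=(4g-3)/9$. The inequality $g\geq9\tau^2\geq10\tau-8$ gives
\begin{equation}\label{eq:twenty}
20(9d-4g-5)\geq g+8.
\end{equation}
In particular $9d-4g-5\geq1$, that is, $d-1\geq w_0$.

\medskip
\textbf{Step 1. A destabilising sheaf of rank two.}
The sheaves $I_{D_b}$ on $S$ have $\ell=2$, and for $w=d-1$ their linear form is
\[\lambda(r,c,s)=s+(d-1)(r+3c).\]
By (\ref{eq:class}) and our assumption, $\lambda(\vv(I_D))=\delta(D)-(3d-3)x(D)>0$. By Lemma \ref{lem:pos}, for all but finitely many $b$ there is a subobject $A\subset I_{D_b}$ with $\lambda(A)>0$. By Lemma \ref{lem:minimal}, it is a torsion-free sheaf in $\mathsf T$ with $\ell(A)=1$. Each slope stable factor of $A$ has $\ell\geq1$, so $A$ is slope stable.

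Write $v(A)=(r,c,s)$. From $3c+2r=1$ we get $r\equiv2\pmod 3$ and $9c^2=4r(r-1)+1$. The condition $\lambda(A)>0$ reads $s>(d-1)(r-1)$. Combined with (\ref{eq:mukai}), it yields
\[r(r-1)(9d-4g-5)<g+8.\]
By (\ref{eq:twenty}) we have $r<5$. Hence $r=2$ and $c=-1$, and
\[c_2(A)=g+1-s\leq g+1-d=d+\tau-1.\]

\medskip
\textbf{Step 2. A family containing $D$.}
The sheaves $A$ form a bounded family. After a finite base change, such a sheaf $A_\eta$ and a non-zero map $A_\eta\to I_{D_\eta}$ therefore exist over the generic point $\eta$ of $B$. By Langton's theorem \cite{La}, $A_\eta$ extends to a flat family of slope semistable torsion-free sheaves over $B$. These are stable, since they have rank $2$ and $c=-1$.

Let $\G$ be the reflexive hull of this family. Its fibres are torsion-free and agree with the previous ones outside finite sets, so they are slope stable. After twisting $\G$ by a line bundle on $B$, the map $A_\eta\to I_{D_\eta}$ extends to a map $\varphi:\G\to\oo_{B\times S}$ that is non-zero on every fibre. By stability, and since $\mathrm{Pic}(S)=\mathbb ZH$, the map on each fibre has cokernel of finite length. The kernel of $\varphi$ is reflexive of rank one, hence invertible. We obtain an exact sequence
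\begin{equation}\label{eq:serre}
0\to N^{-1}(-H)\to\G\to I_{W_0}\to0,
\end{equation}
where $N$ is a line bundle on $B$ and $W_0$ is finite over $B$. At every closed point $\G$ has depth at least $2$, and by (\ref{eq:serre}) so does $I_{W_0}$. Thus $\oo_{W_0}$ has no closed associated points, and $W_0$ is flat over $B$.

Define $W$ by $I_W=I_{W_0}\cap I_D$. It is flat over $B$, because $\oo_W\subset\oo_{W_0}\oplus\oo_D$. The sheaf $\F:=\varphi^{-1}(I_D)$ fits into
\begin{equation}\label{eq:F}
0\to N^{-1}(-H)\to\F\to I_W\to0.
\end{equation}
Its fibres are torsion-free and agree with those of $\G$ outside finite sets, so they are slope stable. Let $d+e$ be the degree of $W$. Then $v(\F_b)=(2,-1,g+1-d-e)$. From (\ref{eq:mukai}) and the inclusion $A_\eta\subset\F_\eta$ we get
\begin{equation}\label{eq:e}
\tau/2\leq e\leq\tau-1.
\end{equation}

It suffices to show that $W\subset B\times C$. Indeed, by stability the restriction of (\ref{eq:F}) to a fibre does not split, so $H^1(S,I_{W_b}(H))\neq0$ by Serre duality. The restriction $H^0(S,H)\to H^0(C,\omega_C)$ is surjective. If $W_b\subset C$, then $W_b$ is therefore a divisor that fails to impose independent conditions on $\omega_C$, and so $h^0(C,W_b)\geq2$. Adding $\tau-1-e$ points gives the required divisor.

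\medskip
\textbf{Step 3. The residual family.}
Put $\R:=I_D/I_W$, which we view as an ideal of $\oo_{W_0}$. Let $E\subset B\times S$ be defined by the annihilator of $\R$. It is flat over $B$, since $\oo_E\subset\mathcal{E}nd(\R)$. Twisting (\ref{eq:serre}) by $H$ and composing two connecting maps, we get
\[\epsilon:\pi_*\oo_{W_0}(H)\to R^1\pi_*I_{W_0}(H)\to R^2\pi_*\pi^*N^{-1}\cong N^{-1}.\]
The sheaf $\G_\eta$ is locally free, so the class of (\ref{eq:serre}) generates the dualising module of the generic fibre of $W_0$. This is the Cayley--Bacharach property in the Serre correspondence \cite[Theorem 5.1.1]{HL}. Equivalently, the pairing $(f,t)\mapsto\epsilon(ft)$ between $\pi_*\oo_{W_0}$ and $\pi_*\oo_{W_0}(H)$ is perfect at $\eta$.

The orthogonal complement of an ideal under this pairing is its annihilator. Hence $\epsilon$ induces a map
\begin{equation}\label{eq:V}
V:=\pi_*\R(H)\otimes N\longrightarrow(\pi_*\oo_E)^\vee
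\end{equation}
that is an isomorphism at $\eta$. It is injective, since $V$ is torsion-free. The pairing respects the decomposition of the generic fibre of $W_0$ into its connected components, so $[\R]=[E]$. Thus $E$ is a family of degree $e$, and $\deg V\leq\delta(E)$.

\medskip
\textbf{Step 4. Positivity for $\F$.}
Write $x=x(D)$, $y=x(E)$, $h=\deg N$ and $u=2x+2y-h$. Since $v(\oo_S(-H))=(1,-1,g)$, formulas (\ref{eq:rr}), (\ref{eq:vv}) and (\ref{eq:F}) give
\[\vv(\F)=\bigl(-h,\ h-x-y,\ \delta(D)-\deg V+(2g-2)y-(g-e)h\bigr).\]
The fibres of $\F$ lie in $\mathsf T$ and have $\ell=1$. Their linear form is
\[\lambda_w(r,c,s)=s-wr-(g+1-d-e-2w)(3c+2r).\]
Substituting $h=2x+2y-u$, we find
\[\lambda_w(\vv(\F))=-\theta(D)+ex+(g-1-d+e)y-\deg V+(2g+1-d-2e-3w)u.\]
By Lemmas \ref{lem:minimal} and \ref{lem:pos}, this is non-positive for all $w\geq w_0$. Letting $w\to\infty$ shows that $u\geq0$. Now take $w=w_0$, and use $\deg V\leq\delta(E)\leq(e\sqrt g+e-1)y$, which follows from (\ref{eq:sqrt}). The result is
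\begin{equation}\label{eq:key}
\theta(D)\geq ex+(g-d-e\sqrt g)\,y+\Bigl(\frac g6+1+\frac\tau2-2e\Bigr)u.
\end{equation}

\medskip
\textbf{Step 5. The family $W$ lies on $C$.}
Suppose that it does not. The equation of $B\times C$ is a section of $I_D(H)$, and its image in $\R(H)$ is then non-zero. This gives a non-zero map $N\to V$ and, by (\ref{eq:V}), a non-zero map $\pi_*\oo_E\to N^{-1}$. Lemma \ref{lem:quot} yields $h\leq(4\sqrt g+2)y$, that is,
\[x\leq2\sqrt g\,y+u/2.\]
Since $e<\tau$, inequality (\ref{eq:key}) now gives
\[\theta(D)-\tau x\geq\bigl(g-d-(2\tau-e)\sqrt g\bigr)y+\Bigl(\frac g6+1-\frac{3e}2\Bigr)u.\]
By (\ref{eq:e}) and $3\tau\leq\sqrt g$, we have $(2\tau-e)\sqrt g\leq g/2$ and $9e\leq g$. Moreover (\ref{eq:e}) forces $\tau\geq2$, so $g-d\geq g/2$. Both coefficients are therefore non-negative. Hence $\theta(D)\geq\tau x$, contrary to our assumption.
\end{proof}

\section{Degeneration to a cuspidal curve}\label{sec:cusp}
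A finite subscheme $W$ of an integral Gorenstein curve $X$ will be called \textit{special} if $H^0(\omega_X)\to H^0(\omega_X|_W)$ is not surjective. On a smooth curve this means that $W$ moves in a pencil. It remains to treat families whose fibres lie in special subschemes of length $d+\tau-1$. We do this first on a cuspidal curve.

\subsection{The case of cuspidal rational curves}
Let $X$ be a rational curve whose singularities are $g$ ordinary cusps. We identify its points with those of its normalisation $\p^1$ and denote the cusps by $p_1,\dots,p_g$.

\begin{lem}\label{lem:mult}
Let $W\subset X$ be special of length $m$, and let $m_q$ be its length at a point $q$. Then
\[\sum_{q\text{ smooth}}\max(m_q-1,0)\leq2m-2-g.\]
\end{lem}
\begin{proof}
We have $h^1(I_W\otimes\omega_X)\geq2$. By duality there is a non-constant rational function $\phi$ with $\phi I_W\subset\oo_X$. View $\phi$ as a map $\p^1\to\p^1$. Let $P_q\geq0$ be its pole order at $q$ and $R_q\geq0$ its ramification order, and set $c_q=2(m_q-P_q)+R_q$. The Riemann--Hurwitz formula gives $\sum_qc_q=2m-2$.

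At a smooth point we have $P_q\leq m_q$ and $R_q\geq P_q-1$, so $c_q\geq\max(m_q-1,0)$. It remains to show that $c_q\geq1$ at a cusp.

If $m_q=0$, then $\phi\in\oo_{X,q}$, so $P_q=0$ and $R_q\geq1$. If $m_q>0$ and $P_q=0$, then $c_q\geq2$. Suppose that $P_q\geq1$. The orders of the elements of $\oo_{X,q}$ form the semigroup $\Lambda=\{0,2,3,\dots\}$, and exactly $m_q$ of them are not orders of elements of $I_W$. These include every $j\in\Lambda$ with $j-P_q\notin\Lambda$, and there are $\max(P_q,2)$ such $j$. So either $m_q>P_q$, or $m_q=P_q\geq2$ and $R_q\geq1$. In both cases $c_q\geq1$.
\end{proof}

Next comes the ramification count. Let $\Delta\subset B\times\p^1$ be an effective divisor, flat over $B$. Choose a coordinate $z$ and $g'$ distinct points $z_i\in\mathbb C$ such that $\Delta$ contains neither $B\times\{\infty\}$ nor any $B\times\{z_i\}$. Let $f(z)$ be an equation of $\Delta$, and put
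\[\phi_i:=\frac{f'(z_i)}{f(z_i)}\in\mathbb C(B),\qquad \Sigma(\Delta):=\sum_{i=1}^{g'}\deg\phi_i,\]
where constants have degree $0$. Write $\Delta_{\mathrm{red}}=\Delta_1+\Delta_2$, where $\Delta_1$ is the sum of the components that have multiplicity one in $\Delta$. Let $n_j$ and $x_j$ be the degrees of $\Delta_j$ over $B$ and over $\p^1$, respectively.

\begin{lem}\label{lem:plucker}
We have
\begin{align}
\Sigma(\Delta)&\geq(g'+2-2n_1-2n_2)(x_1+x_2),\label{eq:pl1}\\
\Sigma(\Delta)&\geq(g'+2-n_1-2n_2)\,x_2-n_2x_1.\label{eq:pl2}
\end{align}
\end{lem}
\begin{proof}
We may assume that $\Delta\neq0$. Put $n=n_1+n_2$ and $\xi=x_1+x_2$. Factor $f=\prod f_\alpha^{a_\alpha}$ according to the components of $\Delta$. Then $f'/f=G/F$, where
\[F=\prod_\alpha f_\alpha,\qquad G=\sum_\alpha a_\alpha f_\alpha'\prod_{\beta\neq\alpha}f_\beta.\]
These are sections of $M\boxtimes\oo(n)$ and $M\boxtimes\oo(n-1)$, for a line bundle $M$ of degree $\xi$ on $B$. They have no common component, so the scheme $\{F=G=0\}$ has length $(2n-1)\xi$. Its intersection with $B\times\{z_i\}$ has length $\xi-\deg\phi_i$. Its intersection with $B\times\{\infty\}$ has length $\xi$, because the leading coefficient of $G$ is a constant multiple of that of $F$. Hence
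\[g'\xi-\Sigma(\Delta)+\xi\leq(2n-1)\xi,\]
which is (\ref{eq:pl1}).

For (\ref{eq:pl2}), write $\phi_i=\phi_{i,1}+\phi_{i,2}$, where the summands belong to $\Delta_1$ and $\Delta-\Delta_1$. Fix $b\in B$, and let $P,P_1,P_2\geq0$ be the pole orders of these three functions at $b$. Then $P\geq P_2-\min(P_1,P_2)$. We claim that $\min(P_1,P_2)$ is at most the intersection multiplicity of $\Delta_1$ and $\Delta_2$ at $(b,z_i)$.

Extend the valuation at $b$ to an algebraic closure of $\mathbb C(B)$. The function $\phi_{i,j}$ is a sum of terms $a_\alpha/(z_i-\zeta)$, where $\zeta$ runs over the roots of $\Delta_j$. If $P_1,P_2>0$, there are thus roots $\zeta_j$ of $\Delta_j$ with $\mathrm{val}(\zeta_j-z_i)\geq P_j$, and so $\mathrm{val}(\zeta_1-\zeta_2)\geq\min(P_1,P_2)$. The intersection multiplicity is the sum of the positive numbers $\mathrm{val}(\zeta_1-\zeta_2)$ over all pairs of roots specialising to $z_i$. This proves the claim.

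Summing over $b$ and $i$ gives
\[\Sigma(\Delta)\geq\Sigma(\Delta-\Delta_1)-n_1x_2-n_2x_1.\]
We conclude by applying (\ref{eq:pl1}) to $\Delta-\Delta_1$.
\end{proof}

\begin{prop}\label{prop:cusp}
Assume that $g\geq9\tau^2$. Let $Z$ be a family of degree $d$ on $X$, each fibre of which is contained in a special subscheme of length $d+\tau-1$. Then $\theta(Z)\geq\tau x(Z)$.
\end{prop}
\begin{proof}
Let $Z_i\subset B\times X$ be the closure of the part of the generic fibre of $Z$ supported at the cusp $p_i$, and let $l_i\geq0$ be its degree. Let $\Delta\subset B\times\p^1$ be the closure of the remaining part. It has degree $d'=d-\sum l_i$ over $B$. Its equation $f$ is a section of $M\boxtimes\oo(d')$, where $M$ has degree $x:=x(Z)$, and so $\deg\pi_*\oo_\Delta=-(d'-1)x$. Choose the coordinate $z$ so that $\infty$ is not a cusp and $B\times\{\infty\}\not\subset\Delta$.

We first split $\theta(Z)$ into contributions of the cusps. Regard $\widetilde\oo:=\oo_{B\times\p^1}$ as a sheaf on $B\times X$. In a neighbourhood of $B\times\{p_i\}$, let $\mathcal Q_i=\widetilde\oo/I_{Z_i}$, and let $\mathcal K_i\subset\mathcal Q_i$ be the image of $\widetilde\oo(-\Delta)$. We view both as sheaves on $B$. Taking the derivative at $p_i$ gives an exact sequence
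\[0\to\pi_*\oo_{Z_i}\to\mathcal Q_i\to\oo_B\to0.\]
So $\mathcal Q_i$ is a vector bundle of rank $l_i+1$ with the same degree as $\pi_*\oo_{Z_i}$. The subsheaf $\mathcal K_i$ has full rank, because $B\times\{p_i\}\not\subset\Delta$. By flatness, $\oo_Z$ is the image of $\oo_{B\times X}$ in $\oo_\Delta\oplus\bigoplus_i\oo_{Z_i}$. Hence the sequence
\[0\to\pi_*\oo_Z\to\pi_*\oo_\Delta\oplus\bigoplus_i\pi_*\oo_{Z_i}\to\bigoplus_i\mathcal Q_i/\mathcal K_i\to0\]
is exact. It follows that $\delta(Z)=(d'-1)x-\sum_i\deg\mathcal K_i$, and therefore
\[\theta(Z)=\sum_{i=1}^g\deg(\mathcal K_i\otimes M).\]

The bundle $\mathcal K_i\otimes M$ is generated by the global sections $(z-p_i)^jf$ with $j\geq0$, so its degree is non-negative. If $l_i=0$, it is the subsheaf of $M$ generated by $f'(p_i)$ and $f(p_i)$, and its degree is that of the function $f'(p_i)/f(p_i)$. Thus $\theta(Z)\geq\Sigma(\Delta)$, where $\Sigma(\Delta)$ is formed with the cusps at which $l_i=0$. Their number $g'$ satisfies $g'\geq g-d+d'$.

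Put $k=d'-n_1-n_2$. Lemma \ref{lem:mult}, applied to a special subscheme containing a general fibre of $Z$, gives
\[k\leq2(d+\tau-1)-2-g=\tau-2.\]
We have $n_2\leq k$ and $n_1+2n_2\leq d'$. The multiplicities of $\Delta$ are at most $k+1$, so $x\leq x_1+(k+1)x_2$. By Lemma \ref{lem:plucker}, $\theta(Z)$ is at least $(\tau+2k)(x_1+x_2)$ and at least $(d+\tau)x_2-kx_1$. Hence
\begin{align*}
\theta(Z)-\tau x&\geq k(2x_1-\tau x_2),\\
\theta(Z)-\tau x&\geq(d-\tau k)x_2-(\tau+k)x_1.
\end{align*}
If $2x_1\geq\tau x_2$, the first inequality proves the proposition. Otherwise the second gives $\theta(Z)-\tau x\geq(d-2\tau^2)x_2$. This is non-negative, since $2d=g+2-\tau\geq8\tau^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We begin by recalling how $X$ arises as a limit of curves on K3 surfaces. Let $S_0$ be an elliptic K3 surface with irreducible fibres and a section $R$, and let $F_1,\dots,F_g$ be distinct smooth fibres. The flag curve
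\[C_0=R+F_1+\dots+F_g\]
is stable of genus $g$. Its class $H_0$ satisfies $H_0^2=2g-2$, $H_0\cdot R=g-2$ and $H_0\cdot F_i=1$, so it is ample and primitive.

The moduli space of primitively polarised K3 surfaces of genus $g$ is irreducible, and the surfaces of Picard rank one form the complement of countably many divisors. Hence there is a family of polarised K3 surfaces $(S_t,H_t)$ over a smooth connected affine curve $T$ whose fibre at a point $0\in T$ is $(S_0,H_0)$, and such that $\mathrm{Pic}(S_t)=\mathbb ZH_t$ for all but countably many $t$. The spaces $H^0(S_t,H_t)$ form a vector bundle on $T$. Choose a section that defines $C_0$ at $0$ and a smooth curve at some other point. After shrinking $T$, we obtain a family of stable curves $C_t\in|H_t|$ that are smooth for $t\neq0$.

By \cite[Theorem 1.1]{HH}, replacing elliptic tails by ordinary cusps defines a morphism from the stack of stable curves to the stack of pseudostable curves. This gives a flat projective family $\mathcal X\to T$ with fibre $C_t$ over $t\neq0$, and with a $g$-cuspidal rational curve $X$ over $0$.

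Special subschemes form a degeneracy locus in $\mathrm{Hilb}^{d+\tau-1}(\mathcal X/T)$. The nested Hilbert scheme is proper over $T$, so the subschemes of length $d$ contained in a special subscheme of length $d+\tau-1$ form a closed subset
\[\mathcal Y\subset\mathrm{Hilb}^d(\mathcal X/T).\]
On $\mathrm{Hilb}^d(\mathcal X/T)$ consider the line bundle
\[\mathcal N=\det\bigl(\omega_{\mathcal X/T}^{[d]}\bigr)^{3d-3}\otimes\det\bigl(\oo_{\mathcal X}^{[d]}\bigr)^{2g+1-3d}.\]
By (\ref{eq:rr}) and (\ref{eq:class}), its degree along a family $Z$ on a fibre of $\mathcal X$ is $(2g-2)\bigl(\theta(Z)-\tau x(Z)\bigr)$.

Proposition \ref{prop:cusp} shows that $\mathcal N$ is nef on $\mathcal Y_0$. By Lemma \ref{lem:special} we can choose $t\neq0$ such that $\mathcal N$ is nef on $\mathcal Y_t$ and $\mathrm{Pic}(S_t)=\mathbb ZH_t$. By Proposition \ref{prop:pencil}, any curve in $(C_t)_d$ on which $\theta-\tau x$ is negative lies in $\mathcal Y_t$. So there is no such curve, and $\theta-\tau x$ is nef on $(C_t)_d$. By Lemma \ref{lem:special} again, it is nef on $C_d$ for a very general curve $C$.

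If $g$ is even and $l$ is a $g^1_{g/2+1}$, then $(\theta-\tau x)\cdot\Gamma_d(l)=0$ by Lemma \ref{lem:gamma}. Together with the description of the other boundary ray recalled in the Introduction, this proves (i). If $g$ is odd, then $\tau\leq\nu_d(C)<\tau+1$ by Theorem \ref{thm:bounds}, which proves (ii).\qed

\end{document}
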